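\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\std}{\operatorname{std}}
\newcommand{\spin}{\operatorname{spin}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
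\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Cubic and quartic Asai $L$-functions]{On twisted cubic and quartic Asai $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the meromorphic continuation and a functional equation for the Asai $L$-function of a non-dihedral cusp form on $\GL_2$ over a cubic extension of number fields, twisted by a cusp form on $\GL_2$, or on $\GL_3$ if the extension is cyclic. We deduce the same properties for the degree $16$ Asai $L$-function of every cusp form on $\GL_2$ over every quartic extension. No condition is imposed on the base field or at the archimedean places.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $E/F$ be an extension of number fields of degree $d$, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A_E)$. The $L$-group $\GL_2(\C)^d\rtimes W_F$ of $\Res_{E/F}\GL_2$ acts on $(\C^2)^{\otimes d}$, the Weil group permuting the factors. Composing with the local parameters of $\pi$, we obtain a collection $\As_{E/F}(\pi)$ of local parameters of dimension $2^d$. If $\tau$ is a unitary cuspidal representation of $\GL_m(\A_F)$, we can then form a complete $L$-function $\Lambda(s,\As_{E/F}(\pi)\otimes\tau)$ and its epsilon factor. Langlands' conjectures predict that this function is meromorphic on $\C$ and that
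\begin{equation}\label{FE}
\Lambda(s,\As_{E/F}(\pi)\otimes\tau)=R(s)\,\varepsilon(s,\As_{E/F}(\pi)\otimes\tau)\,\Lambda(1-s,\As_{E/F}(\pi^\vee)\otimes\tau^\vee)
\end{equation}
with $R(s)=1$.

These $L$-functions were introduced by Asai \cite{As77} for $d=2$, and they arise for all $d$ in Langlands' work on Shimura varieties \cite{La79}. For $d=2$, Ramakrishnan \cite{Ra02} and Krishnamurthy \cite{Kr03} proved that $\As_{E/F}(\pi)$ is automorphic, which settles the question for all $m$. The case $d=3$, $m=1$ is covered by the integral of Garrett \cite{Ga87} and of Piatetski-Shapiro and Rallis \cite{PSR87}, and by the Langlands--Shahidi method \cite{Sh88}. The case $d=4$, $m=1$ was treated by Ramakrishnan \cite[Theorem 7.1]{Ra04} when $E/F$ has a quadratic subextension. This leaves the quartic extensions with Galois group $A_4$ or $S_4$, as well as the cubic extensions with $m\geq2$. In these cases the local factor at a place whose Frobenius is a $3$-cycle cannot be recovered from an extension over which the $L$-function is of Rankin--Selberg type.

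Let $T$ be a finite set of finite places of $F$. We say that \eqref{FE} \emph{holds up to $T$} if $R(s)$ is a product over $v\in T$ of nonzero rational functions of $q_v^{-s}$. When $T$ is empty, we mean that $R(s)$ is a cube root of unity. Our first result concerns cubic extensions.

\begin{thm}\label{main1}
Let $E/F$ be a cubic extension of number fields and assume that $\pi$ is not dihedral. Assume that $m\leq 2$, or that $m=3$ and $E/F$ is cyclic. Then $\Lambda(s,\As_{E/F}(\pi)\otimes\tau)$ is meromorphic on $\C$. Equation \eqref{FE} holds up to the set $T$ of finite places $v$ such that $E\otimes_FF_v$ is a field and $\pi_v$ is supercuspidal.
\end{thm}

Our second result covers every quartic extension and every $\pi$.

\begin{thm}\label{main2}
Let $E/F$ be a quartic extension of number fields and let $\chi$ be a unitary Hecke character of $F$. Then $\Lambda(s,\As_{E/F}(\pi)\otimes\chi)$ is meromorphic on $\C$. Equation \eqref{FE} holds up to the set $T$ of finite places $v$ such that $\pi$ is supercuspidal at some place above $v$ and the decomposition group of $v$ in the Galois closure of $E/F$ has order divisible by $3$.
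\end{thm}

If $T$ is empty and the parameter is self-dual, then applying \eqref{FE} twice gives $R^2=1$, and hence $R=1$. For example, the quartic Asai $L$-function of a form with trivial central character and squarefree level satisfies exactly the predicted functional equation. The theorems apply to Maass forms and to fields with complex places. They say nothing about the number of poles, and we do not prove that $\As_{E/F}(\pi)$ is automorphic.

The essential case is that of a cyclic cubic extension, with associated character $\omega$. The automorphic induction of $\Ad\pi$ is an orthogonal representation of $\GL_9$, and together with the trivial character it comes from a generic cusp form on $\GSO_{10}$. The half-spin parameter of this form ought to be $\As_{E/F}(\pi)\otimes(\omega\oplus\omega^2)$, and half-spin $L$-functions twisted by $\GL_2$ and $\GL_3$ occur in Eisenstein series on $E_7$ and $E_8$. However, the construction determines the half-spin parameter only up to an unknown scalar at each place. We determine these scalars by base change to $E$, where the form becomes endoscopic. The signs survive because the degree is odd. Playing a lift that loses signs against one that loses cube roots of unity goes back to Langlands' treatment of tetrahedral representations \cite{La80}.

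We use the stabilization of the twisted trace formula \cite{MW16}, Arthur's classification \cite{Ar13} as completed in \cite{AGIKMS}, and Xu's results on similitude groups \cite{Xu18,Xu21}. These works, and hence our theorems, depend on the twisted weighted fundamental lemma. Its remaining cases are proved in the recent preprint \cite{HD26}.

The paper is organized as follows. Section \ref{sec:par} sets up the formalism of parameters and lists the known transfers that we need. Section \ref{sec:gso} recalls results on $\GSO_{10}$ and its gamma factors, and Section \ref{sec:lem} contains two algebraic lemmas. In Section \ref{sec:main1} we prove Theorem \ref{main1}, assuming a proposition that is established in Section \ref{sec:prop}. Section \ref{sec:quartic} proves Theorem \ref{main2}.

\section{Parameters and their $L$-functions}\label{sec:par}

\begin{defn}
A parameter over $F$ is a collection $\fa=(\fa_v)$ of local Langlands parameters for a fixed general linear group, one at each place. We require that $\fa_v$ be unramified for almost all $v$, and that the Frobenius eigenvalues and their inverses be bounded by a fixed power of $q_v$. We call $\fa$ meromorphic if $\Lambda(s,\fa)$ and $\Lambda(s,\fa^\vee)$ continue meromorphically to $\C$. In that case we put
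\[
\Delta(\fa)=\frac{\Lambda(s,\fa)}{\varepsilon(s,\fa)\Lambda(1-s,\fa^\vee)}.
\]
\end{defn}

At a finite place we regard $\fa_v$ as a Weil--Deligne representation. Its gamma factor depends only on the underlying representation of the Weil group $W_{F_v}$. We identify an isobaric automorphic representation of a general linear group with its parameter, and call such parameters automorphic.

Sums, tensor products, restriction $\fa\mapsto\fa_K$ to a finite extension $K/F$, induction, and $\As$ are defined place by place. If $E\otimes_FK=\prod_iE_i$, then
\begin{equation}\label{mackey}
\As_{E/F}(\pi)_K=\bigotimes_i\As_{E_i/K}(\pi_{E_i}).
\end{equation}
If two of $\fa$, $\fb$, $\fa\oplus\fb$ are meromorphic, then so is the third, and $\Delta(\fa\oplus\fb)=\Delta(\fa)\Delta(\fb)$. For a Hecke character $\eta$ of $K$, the parameters $\fa_K\otimes\eta$ over $K$ and $\fa\otimes\Ind_K^F\eta$ over $F$ have the same global $L$-function and epsilon factor.

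The following operations take automorphic parameters to automorphic parameters, with compatibility at every place:
\begin{itemize}
\item base change and induction for cyclic extensions of prime degree \cite{AC89};
\item base change for $\GL_2$ along any cubic extension \cite{JPSS81};
\item $\Ad$ and $\Sym^3$ on $\GL_2$ \cite{GJ78,KS02a};
\item the tensor product on $\GL_2\times\GL_2$ and $\GL_2\times\GL_3$ \cite{Ra00,KS02a};
\item $\As$ on $\GL_2$ for a quadratic extension \cite{Ra02,Kr03}.
\end{itemize}
For the second operation, compatibility at the remaining places follows in the usual way by comparing the functional equations of $\pi_K\otimes\eta$ and $\pi\otimes\Ind\eta$ for all $\eta$.

\begin{thm}\label{known}
In each of the following cases $\fa$ is meromorphic and $\Delta(\fa)=1$.
\begin{enumerate}
\item $\fa$ is a tensor product of two automorphic parameters.
\item $\fa$ comes from a representation of the global Weil group $W_F$.
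\item $\fa=\As_{E/F}(\pi)\otimes\chi$, where $E/F$ is quartic with a quadratic subextension.
\end{enumerate}
\end{thm}

Part (1) is Rankin--Selberg theory, and (2) is in \cite{Ta79}. Part (3) is \cite[Theorem 7.1]{Ra04}. Its proof reduces to quadratic Asai $L$-functions of general linear groups, whose local factors agree with ours by \cite{BP21}.

\section{Orthogonal similitude groups and gamma factors}\label{sec:gso}

Let $\GSO_{2n}$ be the split connected group of orthogonal similitudes. Its dual group is $\GSpin(V)$, where $V$ is a complex quadratic space of dimension $2n$. We view this group inside the even Clifford algebra $C^+(V)$. Let $\std:\GSpin(V)\to\SO(V)$ be the action by conjugation, whose kernel is $\C^\times$. Let $N$ be the spinor norm, and let $\spin$ be a half-spin representation. For $z\in\C^\times$ we have $N(z)=z^2$ and $\spin(z)=z$.

Write $c(\Xi_v)$ for the Satake classes of an automorphic representation $\Xi$. Twisting $\Xi$ by a Hecke character $\eta$ of the similitude factor multiplies $c(\Xi_v)$ by $\eta(\varpi_v)$. The central character of $\Xi$ corresponds to $N$.

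If $\Xi$ is discrete, then by \cite[Theorem 1.5.2]{Ar13} the classes $\std c(\Xi_v)$ are almost everywhere those of an isobaric representation of $\GL_{2n}$. We call it the \emph{standard transfer} of $\Xi$. The same holds if $\Xi$ is a constituent of a representation induced from a discrete representation of a proper Levi subgroup. In that case the standard transfer contains $\lambda\boxplus\lambda^\vee$ for some cuspidal $\lambda$.

We call an isobaric representation of $\GL_{2n}$ \emph{discrete orthogonal} if it has trivial central character and is a sum of distinct self-dual cuspidal representations of orthogonal type. A self-dual cuspidal representation of odd degree is always of orthogonal type.

\begin{thm}[\cite{GRS11}, {\cite[\S7]{CKPSS04}}]\label{descent}
Let $\Phi$ be a discrete orthogonal representation of $\GL_{10}(\A_F)$.
\begin{enumerate}
\item There is a globally generic unitary cuspidal representation of $\GSO_{10}(\A_F)$ with standard transfer $\Phi$.
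\item Let $\Xi$ be any such representation, and let $v$ be a finite place at which $\Phi_v|_{W_{F_v}}$ has the form $\lambda\oplus\lambda^\vee$. Then the supercuspidal support of $\Xi_v$ lies on a Levi subgroup $\prod_i\GL_{n_i}\times\GL_1$, and its parameter $y:W_{F_v}\to\GSpin(V)$ satisfies $\std\circ y\cong\Phi_v|_{W_{F_v}}$.
\end{enumerate}
\end{thm}

The references treat $\SO_{10}$. For (1), extend a generic cusp form on $\SO_{10}$ to $\GSO_{10}$ as in \cite[Lemma 5.3]{Xu18}, and take an irreducible component with a nonzero Whittaker coefficient. For (2), the transfer is compatible with supercuspidal support. A generic supercuspidal factor on a smaller orthogonal group would contribute a multiplicity-free sum of self-dual representations \cite[Theorem 7.3]{CKPSS04}. This is impossible, since every self-dual irreducible representation has even multiplicity in $\lambda\oplus\lambda^\vee$.

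\begin{thm}[{Xu \cite[Theorems 1.1 and 1.2]{Xu21}}]\label{xu}
Let $\Xi_1$, $\Xi_2$, $\Xi$ be discrete automorphic representations of $\GSO_6$, $\GSO_4$, $\GSO_{10}$ over a number field. Suppose that their standard transfers are discrete orthogonal and equal to $\Phi_1$, $\Phi_2$, $\Phi_1\boxplus\Phi_2$. Suppose also that $\Phi_2$ has no constituent of GL-type in the sense of \cite{Xu21}. Then there is a Hecke character $\eta$ such that, for almost all $v$,
\[
c(\Xi_v)=\eta(\varpi_v)\,c(\Xi_{1,v})\,c(\Xi_{2,v})
\]
up to the outer automorphism. The product is taken in the Clifford algebra of the orthogonal sum.
\end{thm}

Xu proves that the discrete spectrum with a given standard transfer and central character lies in the twists of one global packet, and that endoscopic transfer respects these packets. Theorem \ref{xu} is the resulting statement at unramified places. The central character plays no role in it, because two possible central characters agree on $\mu_2(\A)$ and so differ by the square of a Hecke character.

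We need only two facts about GL-type. The trivial character is not of GL-type, and two distinct cuspidal representations of the form $\Ad\pi$ are not both of GL-type. These follow from the list after \cite[Theorem 1.2]{Xu21}, by which the hypothesis of that theorem always holds for the endoscopic group $\GSO_{2n}$ of $\GSp_{2n}$, and always holds for $\GSp_6$. For the second fact, apply the latter to the pair $\Ad\pi$ and $\Ad\pi'\boxplus1$.

Fix a nontrivial character $\psi$ of $F\backslash\A_F$, which we omit from the notation.

\begin{thm}[{Shahidi \cite{Sh88}, \cite[Theorem 3.5]{Sh90}}]\label{shahidi}
Let $\Xi$ be a globally generic cuspidal representation of $\GSO_{10}(\A_F)$. For generic representations $\tau_v$ of $\GL_m(F_v)$ with $m\leq3$, there are local factors $\gamma(s,\Xi_v\times\tau_v)$ with the following properties.
\begin{enumerate}
\item For finite $v$ they are nonzero rational functions of $q_v^{-s}$. Twisting $\tau_v$ by $|\det|^t$ replaces $s$ by $s+t$.
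\item If $\tau$ is cuspidal and $S$ is large enough, the partial $L$-function with classes $\spin c(\Xi_v)\otimes c(\tau_v)$ is meromorphic, as is its dual. Its value at $s$ equals $\prod_{v\in S}\gamma(s,\Xi_v\times\tau_v)$ times the value of the dual at $1-s$.
\item Suppose that $v$ is finite and that the supercuspidal support of $\Xi_v$ lies on $\prod_i\GL_{n_i}\times\GL_1$ with all $n_i\in\{1,3\}$. If $y$ is its parameter, then
\[
\gamma(s,\Xi_v\times\tau_v)=\gamma(s,(\spin\circ y)\otimes\tau_v).
\]
\end{enumerate}
\end{thm}

To obtain this, let $M$ be the Levi subgroup of type $D_5\times A_{m-1}$ in the simply connected group of type $E_{5+m}$. The first graded piece of the dual nilradical identifies $\widehat M$ with the image of $\GSpin(V)\times\GL_m(\C)$ in its action on $\spin\otimes\C^m$. Dually, there is a map $M\to\GSO_{10}\times\GL_m$ inducing an isomorphism of adjoint groups. Shahidi's theory applies to a generic constituent of the pullback of $\Xi\otimes\tau$. Part (3) is multiplicativity. Indeed, the supercuspidal support lies on a Levi subgroup of type $A_a\times A_b$ with $a,b\leq2$. Every relative rank one subgroup is therefore of type $A$, and contributes a Rankin--Selberg factor by \cite{Sh84}.

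\section{Two lemmas}\label{sec:lem}

Let $V_1,V_2,V_3$ be copies of a three-dimensional quadratic space, let $V_4$ be a nondegenerate line, and let $V$ be the orthogonal sum of these four spaces. For $i\leq3$ we have $C^+(V_i)=M_2(\C)$ and $\GSpin(V_i)=\GL_2(\C)$. This group acts on $V_i$ by $\Ad$, and its spinor norm is the determinant. The three algebras $C^+(V_i)$ commute in $C^+(V)$.

The cyclic permutation of $V_1,V_2,V_3$, extended by the identity on $V_4$, has a unique lift $t\in\Spin(V)$ of order $3$. Conjugation by $t$ permutes the three algebras. If $\sigma$ generates a group of order $3$, we therefore have a homomorphism
\[
j:\GL_2(\C)^3\rtimes\langle\sigma\rangle\longrightarrow\GSpin(V),\qquad (g_1,g_2,g_3)\sigma^i\longmapsto g_1g_2g_3t^i.
\]
The outer automorphism defined by the reflection in $V_4$ fixes the image of $j$ pointwise. The conjugacy class of $j(g_1,g_2,g_3)$ does not depend on the order of the $g_i$. Let $\As$ be the representation of the source of $j$ on $(\C^2)^{\otimes3}$, and let $\omega$ be a nontrivial character of $\langle\sigma\rangle$.

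\begin{lem}\label{clifford}
We have $\std\circ j\cong\Ind(\Ad)\oplus1$ and $\spin\circ j\cong\As\otimes(\omega\oplus\omega^2)$.
\end{lem}

\begin{proof}
The first assertion holds by construction. The half-spin space has dimension $16$ and is a module over $\bigotimes_{i\leq3}C^+(V_i)=M_8(\C)$. It is therefore $(\C^2)^{\otimes3}\otimes U$ with $\dim U=2$. The element $t$ acts as $\As(\sigma)\otimes u$ for some $u$ with $u^3=1$.

Let $\zeta$ be a primitive cube root of unity. The image of $t$ in $\SO(V_1\oplus V_2\oplus V_3)=\SO_9$ has torus coordinates $(\zeta,\zeta,\zeta,1)$, and $\spin$ restricts to the spin representation of $\Spin_9$. Since $t$ has order $3$, its eigenvalues are computed with the square roots of these coordinates that lie in $\mu_3$. Hence
\[
\tr\spin(t)=2(\zeta+\zeta^{-1})^3=-2.
\]
As $\tr\As(\sigma)=2$, we get $\tr u=-1$. Thus the eigenvalues of $u$ are $\zeta$ and $\zeta^2$.
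\end{proof}

The second lemma says that a cubic extension does not hide quadratic twists of an Asai representation.

\begin{lem}\label{sign}
Let $W'$ be a normal subgroup of index $3$ in a group $W$. Let $\rho$ be the tensor induction to $W$ of a finite-dimensional semisimple complex representation $r$ of $W'$. Let $\mu$ be a character of $W$ with $\mu^2=1$. If $\mu\otimes\rho$ and $\rho$ are isomorphic on $W'$, then they are isomorphic on $W$.
\end{lem}

\begin{proof}
Both representations are semisimple, so we must show that $\tr\rho(g)=0$ whenever $\mu(g)=-1$. For $g\in W'$ this is the hypothesis. For $g\notin W'$, the coset representatives $1,g,g^2$ give
\[
\tr\rho(g)=\tr r(g^3),\qquad \tr\rho(g^3)=(\tr r(g^3))^3.
\]
Since $g^3\in W'$ and $\mu(g^3)=-1$, the second trace vanishes. So does the first.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sec:main1}

Until the last step of this section, $E/F$ is cyclic cubic. Let $\sigma$ generate its Galois group, and regard $\omega$ as a Hecke character of $F$. Put
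\[
\pi_i=\pi^{\sigma^i}\quad(i=1,2,3),\qquad \rho=\As_{E/F}(\pi).
\]
Since $\pi$ is not dihedral, the representations $\Ad\pi_i$ are cuspidal. If they are distinct, then $\phi=\Ind_E^F\Ad\pi$ is a self-dual cuspidal representation of $\GL_9(\A_F)$ with trivial central character. Thus $\phi\boxplus1$ is discrete orthogonal.

\begin{prop}\label{lift}
Assume that the $\Ad\pi_i$ are distinct. There is a globally generic cuspidal representation $\Xi$ of $\GSO_{10}(\A_F)$, with standard transfer $\phi\boxplus1$ and central character $\omega_\pi|_{\A_F^\times}$, such that $\spin c(\Xi_v)$ is the Frobenius class of $\rho_v\otimes(\omega_v\oplus\omega_v^2)$ for almost all $v$.
\end{prop}

Here $\omega_\pi$ is the central character of $\pi$. We postpone the proof to Section \ref{sec:prop} and first draw the consequences.

Fix $\Xi$ as in the proposition. For a generic representation $\tau_v$ of $\GL_m(F_v)$ with $m\leq3$, put
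\[
\delta_v(s,\tau_v)=\frac{\gamma(s,\Xi_v\times\tau_v)}{\gamma(s,\rho_v\otimes(\omega_v\oplus\omega_v^2)\otimes\tau_v)},\qquad
D_v(s,\tau_v)=\prod_{i=0}^2\delta_v(s,\tau_v\otimes\omega_v^i).
\]
By Theorem \ref{shahidi}(3), there is a finite set $S_0$, containing the archimedean places, outside which $\delta_v=1$ for every $\tau_v$.

Let $\tau$ be cuspidal on $\GL_m(\A_F)$ with $m\leq3$. Put $\fa=\rho\otimes\tau$ and $\fb=\fa\otimes(\omega\oplus\omega^2)$. By Theorem \ref{shahidi}(2), $\fb$ is meromorphic and $\Delta(\fb)=\prod_v\delta_v(s,\tau_v)$. On the other hand, $\fa\oplus\fb$ is induced from
\[
\fa_E=(\pi_1\otimes\pi_2)\otimes(\pi_3\otimes\tau_E),
\]
which is a tensor product of two automorphic parameters. Hence $\fa$ is meromorphic, and
\begin{equation}\label{delta}
\Delta(\fa)=\prod_v\delta_v(s,\tau_v)^{-1}.
\end{equation}
Moreover $\fb\otimes(1\oplus\omega\oplus\omega^2)$ is the sum of two copies of $\fa\oplus\fb$. Therefore
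\begin{equation}\label{product}
\prod_vD_v(s,\tau_v)=1.
\end{equation}

\begin{lem}\label{local}
Let $v$ be a finite place, and let $\tau$ be as above.
\begin{enumerate}
\item $D_v(s,\tau_v)$ does not depend on $s$.
\item If $v$ does not split in $E$ and $\pi_v$ is not supercuspidal, then $\delta_v(s,\tau_v)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\ell$ be an odd prime. By the Grunwald--Wang theorem, there is a Hecke character that is unramified of order $\ell$ at $v$ and trivial at the other places of $S_0$. Twist $\tau$ by it in \eqref{product}. We find that $D_v(s,\tau_v)$ is unchanged when $q_v^{-s}$ is multiplied by a primitive $\ell$-th root of unity. A rational function with this property for all $\ell$ is constant.

(2) On $W_{E_v}$, the parameter of $\pi_v$ is a sum $r=\chi_1\oplus\chi_2$ of quasi-characters. It defines a homomorphism $W_{F_v}\to\GL_2(\C)^3\rtimes\langle\sigma\rangle$, and we let $x$ be the composite with $j$. Then
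\[
(\phi_v\oplus1)|_{W_{F_v}}\cong\std\circ x\cong\lambda\oplus\lambda^\vee,\qquad
\lambda=\Ind(\chi_1\chi_2^{-1})\oplus\omega_v\oplus1.
\]
Theorem \ref{descent}(2) gives a parameter $y$ for the supercuspidal support of $\Xi_v$, with all $n_i\in\{1,3\}$ and $\std\circ y\cong\std\circ x$.

These two semisimple orthogonal representations are conjugate under $\mathrm O(V)$. Since $\std\circ x$ commutes with a reflection, they are conjugate under $\SO(V)$. We may thus assume that $y=\mu x$ for a character $\mu$ of $W_{F_v}$. The central character of $\Xi$ gives $N\circ y=N\circ x$, so $\mu^2=1$. By Theorem \ref{shahidi}(3) and Lemma \ref{clifford},
\begin{equation}\label{mu}
\delta_v(s,\tau_v)=\frac{\gamma(s,\mu\otimes\rho_v\otimes(\omega_v\oplus\omega_v^2)\otimes\tau_v)}{\gamma(s,\rho_v\otimes(\omega_v\oplus\omega_v^2)\otimes\tau_v)}.
\end{equation}

From now on regard $\rho_v$ as a representation of $W_{F_v}$. Put $A=\rho_v\otimes(1\oplus\omega_v\oplus\omega_v^2)$. It is induced from a sum of characters of $W_{E_v}$, so its irreducible constituents have dimension at most $3$. Every unitary supercuspidal representation of $\GL_m(F_v)$ is a local component of a cuspidal representation (see \cite[Proposition 5.1]{Sh90}). Hence (1) and \eqref{mu} show that
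\[
\gamma(s,\mu\otimes A\otimes\kappa)/\gamma(s,A\otimes\kappa)
\]
is constant for every irreducible unitary representation $\kappa$ of $W_{F_v}$ of dimension at most $3$.

Let $n(s)$ be the multiplicity of $\kappa^\vee|\cdot|^{-s}$ in $A$. The order of $\gamma(s,A\otimes\kappa)$ at $s$ is $n(s)-n(s-1)$. Since $n(s)=0$ for $|\operatorname{Re}s|$ large, these orders determine $n$. The same applies to $\mu\otimes A$, and so $\mu\otimes A\cong A$. Thus $\mu\otimes\rho_v$ and $\rho_v$ are isomorphic on $W_{E_v}$. They are isomorphic on $W_{F_v}$ by Lemma \ref{sign}, and \eqref{mu} gives $\delta_v=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
\textbf{First step.} Suppose that $E/F$ is cyclic and the $\Ad\pi_i$ are distinct. We have seen that $\fa=\rho\otimes\tau$ is meromorphic. At a place that splits in $E$ we have $D_v=\delta_v^3$, and every archimedean place splits. By Lemma \ref{local}(1) and \eqref{product}, the product of the $\delta_v$ over the split places is constant. By Lemma \ref{local}(2), we have $\delta_v=1$ at the nonsplit places outside $T$. So \eqref{delta} shows that $\Delta(\fa)$ is a constant multiple of $\prod_{v\in T}\delta_v^{-1}$. If $T$ is empty, then $D_v=\delta_v^3$ at every place, and \eqref{product} gives $\Delta(\fa)^3=1$.

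\textbf{Second step.} Suppose that $E/F$ is cyclic and $\Ad\pi^\sigma\cong\Ad\pi$. By \cite[Theorem 4.1.2]{Ra00}, we have $\pi^\sigma\cong\pi\otimes\beta$ for a Hecke character $\beta$. Since $\pi$ has no nontrivial self-twist, $\beta^{1+\sigma+\sigma^2}=1$. Hence $\beta^3$ is trivial on $\A_F^\times$. So is $\beta^2=\omega_\pi^\sigma/\omega_\pi$, and therefore so is $\beta$.

The map $a\mapsto a^\sigma/a$ identifies the compact group $\A_E^\times/E^\times\A_F^\times$ with a closed subgroup of $\A_E^\times/E^\times$. Consequently $\beta=\nu^\sigma/\nu$ for a Hecke character $\nu$. Then $\pi\otimes\nu^{-1}$ is $\sigma$-invariant, and is the base change of a cuspidal representation $\pi_0$. Decomposing $(\C^2)^{\otimes3}$ gives
\[
\rho=\nu|_{\A_F^\times}\otimes\Bigl(\Sym^3\pi_0\ \oplus\ \pi_0\otimes\omega_{\pi_0}\otimes(\omega\oplus\omega^2)\Bigr).
\]
This parameter is automorphic, so Theorem \ref{known}(1) applies.

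\textbf{Third step.} Suppose that $E/F$ is not Galois and $m\leq2$. Let $L$ be its Galois closure, $K$ the quadratic subextension of $L/F$, and $\omega$ a nontrivial character of $\Gal(L/K)$. We have $\Ind_E^F1=1\oplus\Ind_K^F\omega$. For $\fa=\As_{E/F}(\pi)\otimes\tau$, it follows that
\[
\fa\oplus\Ind_K^F(\fa_K\otimes\omega)=\Ind_E^F\fa_E.
\]
Since $E\otimes_FE=E\times L$, formula \eqref{mackey} gives $\fa_E=(\pi\otimes\tau_E)\otimes\As_{L/E}(\pi')$, where $\pi'$ is a Galois conjugate of $\pi_L$. Both factors are automorphic, so $\fa_E$ is meromorphic and $\Delta(\fa_E)=1$.

Also $\fa_K\otimes\omega=\As_{L/K}(\pi_L)\otimes(\tau_K\otimes\omega)$. The representation $\pi_L$ is cuspidal and not dihedral, because $\Ad\pi$ has odd degree and stays cuspidal under quadratic base change. The first two steps thus apply to each cuspidal constituent of $\tau_K\otimes\omega$. Finally, a place of $K$ that does not split in $L$, and at which $\pi_L$ is supercuspidal, lies over a place of $T$. This proves the theorem.
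\end{proof}

\section{Proof of Proposition \ref{lift}}\label{sec:prop}

Put $G=\GSO_{10}$ and $\widehat G=\GSpin(V)$. By Theorem \ref{descent}(1), there is a globally generic unitary cuspidal representation $\Xi$ of $G(\A_F)$ with standard transfer $\phi\boxplus1$. We will show that a twist of $\Xi$ has the required properties. We may assume that its central character is trivial on $\R_{>0}$.

Let $S$ be a sufficiently large finite set of places. For a place $w$ of $E$ above $v\notin S$, of residue degree $f_w\in\{1,3\}$, put $c_w=c(\Xi_v)^{f_w}$. The classes $\std c_w$ are those of
\[
\Phi=\Ad\pi_1\boxplus\Ad\pi_2\boxplus\Ad\pi_3\boxplus1.
\]

The following lemma is a weak base change. The method, in which one shows that the endoscopic side of a twisted trace formula does not cancel, is that of \cite{Lab99} and \cite{Shin24}.

\begin{lem}\label{bc}
There is a discrete automorphic representation $\Xi'$ of $G(\A_E)$ with $c(\Xi'_w)=c_w$ for almost all $w$.
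\end{lem}

\begin{proof}
Let $\widetilde G$ be the twisted space $(\Res_{E/F}G)\rtimes\sigma$. Put $c=(c_w)$, and let $\nu$ be the base change of the infinitesimal character of $\Xi$. The stabilization \cite[X.8.1]{MW16} gives, for test functions $f$ at $S$,
\begin{equation}\label{stab}
I^{\widetilde G}_{\nu,c}(f)=\sum_H\iota(\widetilde G,H)\sum_{(\nu',c')\mapsto(\nu,c)}S^H_{\nu',c'}(f^H).
\end{equation}
Here $H$ runs over the elliptic endoscopic data, and the constants $\iota(\widetilde G,H)$ are positive. The left side is the part of the discrete trace formula with infinitesimal character $\nu$ and Satake classes $c$. The stable distribution $S^H_{\nu',c'}$ is defined inductively, by subtracting from $I^H_{\nu',c'}$ the contributions of the proper elliptic endoscopic groups of $H$.

\textbf{First step.} We list the data $H$. Each is given by a semisimple element $\tilde s\in\widehat G^3\rtimes\sigma$ and a subgroup of the $L$-group that centralizes $\tilde s$ up to a central coboundary. Multiplying $\tilde s$ by a central element removes the coboundary. After conjugation we have $\tilde s=(s,1,1)\sigma$. Its centralizer in $\widehat G^3$ is isomorphic to $\widehat G_s$, which is connected because $\Spin(V)$ is simply connected. It follows that $H$ is split.

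Ellipticity now forces $\widehat G_s$ to be $\widehat G$ or of type $D_2\times D_3$, and in both cases $s^2$ is central. Cubing is surjective on $Z(\widehat G)\cong\C^\times\times\Z/2$, so $s=u^3$ for some $u\in sZ(\widehat G)$. Hence $\tilde s$ is conjugate to $(u,u,u)\sigma$. Thus $H$ is either $G$ or the group $G'=\mathrm G(\SO_4\times\SO_6)$, and its $L$-group is embedded through the diagonal copy of ${}^LG$. The same argument shows that $G'$ is the only proper elliptic endoscopic group of $G$.

\textbf{Second step.} We show that only discrete representations of $G$ contribute on the right. Let $c'$ map to $c$, and suppose that $\std c'$ is the Satake family of an isobaric representation $\Phi'$ of $\GL_{10}(\A_F)$. The base change of $\Phi'$ is $\Phi$. Since $\sigma$ permutes the $\Ad\pi_i$ transitively, \cite{AC89} gives $\Phi'=\phi\boxplus\omega^i$ for some $i$. In particular, $\Phi'$ is not a sum of representations of degrees $4$ and $6$, and it contains no $\lambda\boxplus\lambda^\vee$.

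If $S^{G'}_{\nu',c'}\neq0$, then by its inductive definition $c'$ comes from an automorphic representation of $G'$ or of an iterated endoscopic group of $G'$. These are similitude groups of products of quasi-split even orthogonal groups \cite[\S2.1]{Xu18}. By \cite{Ar13}, the family $\std c'$ would then be a sum of automorphic families of degrees $4$ and $6$. We have just excluded this. So the terms for $G'$ vanish in \eqref{stab}, and $S^G_{\nu',c'}=I^G_{\nu',c'}$.

The terms of $I^G_{\nu',c'}$ attached to proper Levi subgroups vanish as well, since they would produce a summand $\lambda\boxplus\lambda^\vee$. Therefore
\begin{equation}\label{positive}
I^{\widetilde G}_{\nu,c}(f)=\iota(\widetilde G,G)\sum_\Theta m(\Theta)\tr\Theta_S(f^G).
\end{equation}
Here $\Theta$ runs over the unitary discrete representations of $G(\A_F)$ whose invariants map to $(\nu,c)$, and $m(\Theta)$ is the multiplicity. One of these representations is $\Xi$.

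\textbf{Third step.} We choose $f$. At a finite place $v\in S$, let $h_v$ be the characteristic function of a small compact open subgroup fixing a nonzero vector of $\Xi_v$. Every element close to the identity is a cube, and hence a norm. So $h_v$ is the transfer of a function $f_v$ \cite[Propositions 3.1.7 and 3.3.2]{Lab99}.

An archimedean place $v$ splits in $E$, and there the transfer of $f_1\otimes f_2\otimes f_3$ is $f_1*f_2*f_3$. Take each $f_i$ equal to $h*h^*$, where $h$ is finite under the maximal compact subgroup and $\Xi_v(h)\neq0$.

With these choices, every term in \eqref{positive} is nonnegative and the term for $\Xi$ is positive. Hence $I^{\widetilde G}_{\nu,c}\neq0$. So $c$ is the Satake family of a representation of $G(\A_E)$ induced from a discrete representation of a Levi subgroup. The constituents of $\Phi$ are self-dual and distinct, so this Levi subgroup is $G$.
\end{proof}

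\begin{proof}[Proof of Proposition \ref{lift}]
For $v\notin S$, let $x_v$ be the image under $j$ of the Satake class of $\pi$, viewed as a representation of $\Res_{E/F}\GL_2$. For $w\mid v$, put
\[
y_w=j\bigl(c(\pi_{1,w}),c(\pi_{2,w}),c(\pi_{3,w})\bigr).
\]
Write $\sim$ for conjugacy in $\widehat G$. Then $x_v^{f_w}\sim y_w$.

By Lemma \ref{clifford}, the elements $\std c(\Xi_v)$ and $\std x_v$ have the same eigenvalues. They are conjugate under $\mathrm O(V)$, and hence under $\SO(V)$, because $\std x_v$ commutes with a reflection. Thus
\begin{equation}\label{z}
c(\Xi_v)\sim z_vx_v\qquad\text{for some }z_v\in\C^\times.
\end{equation}

We next identify the classes $c_w$. Renumber the $\pi_i$ so that $\Ad\pi_3$ is not of GL-type. The half-spin representations and the spinor norm give isomorphisms
\begin{align*}
\GSpin(V_1\oplus V_2)&\cong\{(g,a)\in\GL_4(\C)\times\C^\times:\det g=a^2\},\\
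\GSpin(V_3\oplus V_4)&\cong\{(g,g')\in\GL_2(\C)^2:\det g=\det g'\}.
\end{align*}
They send $g_1g_2$ to $(g_1\otimes g_2,\det g_1\det g_2)$, and $g_3$ to $(g_3,g_3)$. Dually, $\GSO_6$ and $\GSO_4$ are quotients of $\GL_4\times\GL_1$ and $\GL_2\times\GL_2$ by central copies of $\GL_1$.

The representations $\pi_1$ and $\pi_2$ are not dihedral and are not twists of each other, so $\pi_1\otimes\pi_2$ is cuspidal on $\GL_4$ by \cite{Ra00}. The pairs $(\pi_1\otimes\pi_2,\omega_{\pi_1}\omega_{\pi_2})$ and $(\pi_3,\pi_3)$ therefore define cuspidal representations $\Xi_1$ of $\GSO_6(\A_E)$ and $\Xi_2$ of $\GSO_4(\A_E)$. Their standard transfers are $\Ad\pi_1\boxplus\Ad\pi_2$ and $\Ad\pi_3\boxplus1$, and $c(\Xi_{1,w})c(\Xi_{2,w})\sim y_w$.

Apply Theorem \ref{xu} to the representation $\Xi'$ of Lemma \ref{bc}. Since the outer automorphism fixes $y_w$ and the scalars, we obtain a Hecke character $\eta$ of $E$ such that
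\begin{equation}\label{eta}
c_w\sim\eta(\varpi_w)\,y_w\qquad\text{for almost all }w.
\end{equation}

We claim that $\eta$ can be chosen $\sigma$-invariant. Let $B$ be the group of Hecke characters $\beta$ of $E$ with $\beta(\varpi_w)y_w\sim y_w$ for almost all $w$. Taking spinor norms shows that $B$ is killed by $2$. The classes $c_w$ and $y_w$ depend only on the place of $F$ below $w$. Hence $B$ is stable under $\sigma$, and $\beta=\eta^\sigma/\eta$ belongs to $B$. As $\beta^{1+\sigma+\sigma^2}=1$, we have $\beta^{\sigma^2}/\beta^\sigma=\beta$. So $\eta\beta^\sigma$ is $\sigma$-invariant, and it still satisfies \eqref{eta}. This proves the claim.

Write $\eta=\eta_0\circ N_{E/F}$, and replace $\Xi$ by its twist by $\eta_0^{-1}$. The scalars in \eqref{z} now satisfy
\begin{equation}\label{power}
z_v^{f_w}x_v^{f_w}\sim x_v^{f_w}\qquad\text{for almost all }v.
\end{equation}
Let $\xi$ be the quotient of the central character of $\Xi$ by $\omega_\pi|_{\A_F^\times}$. Taking spinor norms in \eqref{z} gives $\xi(\varpi_v)=z_v^2$. Taking them in \eqref{power} gives $\xi\circ N_{E/F}=1$, so $\xi$ is a power of $\omega$. Twist $\Xi$ by $\xi$. This preserves \eqref{power} and replaces $\xi$ by $\xi^3=1$. Now $\Xi$ has the required central character, and $z_v=\pm1$.

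If $v$ splits, then \eqref{power} says that $c(\Xi_v)\sim x_v$, and Lemma \ref{clifford} gives the result. Suppose that $v$ is inert, and let $\mu$ be the unramified character with $\mu(\varpi_v)=z_v$. By Lemma \ref{clifford}, $\spin c(\Xi_v)$ is the Frobenius class of $\mu\otimes\rho_v\otimes(\omega_v\oplus\omega_v^2)$. Applying $\spin$ to \eqref{power} shows that $\mu\otimes\rho_v$ and $\rho_v$ are isomorphic on $W_{E_w}$. By Lemma \ref{sign} they are isomorphic on $W_{F_v}$. This completes the proof.
\end{proof}

\section{Quartic extensions}\label{sec:quartic}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $\fa=\As_{E/F}(\pi)\otimes\chi$. Let $L$ be the Galois closure of $E/F$, and put $\Gamma=\Gal(L/F)$. By Theorem \ref{known}(3), we may assume that $\Gamma$ is $A_4$ or $S_4$.

Consider the symmetric fourth power $\Sym^4\pi$ of \cite{Ki03}. If it is not cuspidal, then $\pi$ is dihedral, tetrahedral or octahedral, and it is attached to a representation of $W_E$ \cite[Theorem 3.3.7 and Proposition 3.3.8]{KS02b}. In that case Theorem \ref{known}(2) applies.

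Assume now that $\Sym^4\pi$ is cuspidal. The extension $L/E$ is a tower of cyclic extensions of degrees $2$ and $3$, and a cuspidal representation of $\GL_5$ stays cuspidal in such a tower. Hence $\pi_L$ is cuspidal and not dihedral. The same then holds for the base change of $\pi$ to any cubic subextension of $L/E$.

Let $\Gamma$ act on $\C^4$ by permuting a basis $e_1,\dots,e_4$. Let $D$ be the stabilizer of the partition $\{\{1,2\},\{3,4\}\}$, and let $K=L^D$, a cubic extension of $F$. The group $D$ acts on the line spanned by $e_1+e_2-e_3-e_4$ through a quadratic character $\eta$. The three translates of this line span the subspace of vectors with coordinate sum zero. Therefore $\Ind_E^F1=1\oplus\Ind_K^F\eta$, and
\begin{equation}\label{brauer}
\fa\oplus\Ind_K^F(\fa_K\otimes\eta)=\Ind_E^F\fa_E.
\end{equation}

The group $D$ is transitive and imprimitive on the four letters. So $EK/K$ is a quartic extension with a quadratic subextension, and
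\[
\fa_K\otimes\eta=\As_{EK/K}(\pi_{EK})\otimes\chi_K\eta.
\]
By Theorem \ref{known}(3), this parameter is meromorphic and has $\Delta=1$.

Since $\Gamma$ is doubly transitive, $E\otimes_FE=E\times M$, where $M$ is a field that is cubic over each of the two copies of $E$. By \eqref{mackey},
\[
\fa_E=\As_{M/E}(\pi')\otimes(\pi\otimes\chi_E),
\]
where $\pi'$ is the base change of $\pi$ along the other embedding of $E$ in $M$. We saw above that $\pi'$ is cuspidal and not dihedral. By Theorem \ref{main1} with $m=2$, the parameter $\fa_E$ is meromorphic. Its functional equation holds up to the set of places $u$ of $E$ at which $M\otimes_EE_u$ is a field and $\pi'_u$ is supercuspidal.

Let $u$ be such a place, and let $v$ be the place of $F$ below it. The decomposition group of $v$ has order divisible by $3$. Moreover $\pi$ is supercuspidal at some place above $v$, since a local base change of it is supercuspidal. So $v\in T$. By \eqref{brauer}, $\fa$ is meromorphic and $\Delta(\fa)=\Delta(\fa_E)$. This proves the theorem.
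\end{proof}

\begin{thebibliography}{AGIKMS}

\bibitem[Ar13]{Ar13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[AC89]{AC89} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[As77]{As77} T. Asai, \emph{On certain Dirichlet series associated with Hilbert modular forms and Rankin's method}, Math. Ann. 226 (1977).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[BP21]{BP21} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, in Relative trace formulas, Simons Symposia, Springer, 2021.

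\bibitem[CKPSS04]{CKPSS04} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).

\bibitem[Ga87]{Ga87} P. Garrett, \emph{Decomposition of Eisenstein series: Rankin triple products}, Ann. of Math. 125 (1987).

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup. 11 (1978).

\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[JPSS81]{JPSS81} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris 292 (1981).

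\bibitem[Ki03]{Ki03} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[KS02a]{KS02a} H. Kim and F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).

\bibitem[KS02b]{KS02b} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).

\bibitem[Kr03]{Kr03} M. Krishnamurthy, \emph{The Asai transfer to $\GL_4$ via the Langlands--Shahidi method}, Int. Math. Res. Not. (2003).

\bibitem[Lab99]{Lab99} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

\bibitem[La79]{La79} R. Langlands, \emph{On the zeta-functions of some simple Shimura varieties}, Canad. J. Math. 31 (1979).

\bibitem[La80]{La80} R. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Stud. 96, 1980.

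\bibitem[MW16]{MW16} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.

\bibitem[PSR87]{PSR87} I. Piatetski-Shapiro and S. Rallis, \emph{Rankin triple $L$ functions}, Compositio Math. 64 (1987).

\bibitem[Ra00]{Ra00} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).

\bibitem[Ra02]{Ra02} D. Ramakrishnan, \emph{Modularity of solvable Artin representations of $\mathrm{GO}(4)$-type}, Int. Math. Res. Not. (2002).

\bibitem[Ra04]{Ra04} D. Ramakrishnan, \emph{Algebraic cycles on Hilbert modular fourfolds and poles of $L$-functions}, in Algebraic groups and arithmetic, Tata Inst., 2004; arXiv:math/0310162.

\bibitem[Sh84]{Sh84} F. Shahidi, \emph{Fourier transforms of intertwining operators and Plancherel measures for $\GL(n)$}, Amer. J. Math. 106 (1984).

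\bibitem[Sh88]{Sh88} F. Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. 127 (1988).

\bibitem[Sh90]{Sh90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

\bibitem[Shin24]{Shin24} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).

\bibitem[Ta79]{Ta79} J. Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math. 33, part 2, 1979.

\bibitem[Xu18]{Xu18} B. Xu, \emph{$L$-packets of quasisplit $\GSp(2n)$ and $\mathrm{GO}(2n)$}, Math. Ann. 370 (2018).

\bibitem[Xu21]{Xu21} B. Xu, \emph{Global $L$-packets of quasisplit $\GSp(2n)$ and $\mathrm{GO}(2n)$}, arXiv:2103.15300.

\end{thebibliography}

\end{document}
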